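\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Stck}{\mathrm{Stck}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\SL}{SL}

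\numberwithin{equation}{subsection}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

\title{Toric strata and torsion \\ in the Grothendieck ring of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Grothendieck ring of varieties over any field of characteristic zero has additive torsion of every order, and that it is not reduced. The same holds for its localization, for its dimensional completion and for the Grothendieck ring of stacks. The torsion relations come from comparing the toric strata of two affine spaces whose open tori are equivariantly isomorphic, and the torsion classes are detected by ideal class groups.
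\end{abstract}

\tableofcontents

\section*{Introduction}
Let $k$ be a field of characteristic zero. The \emph{Grothendieck ring of varieties} $K_0(\Var_k)$ is generated by the classes $[X]$ of $k$-varieties, subject to the relations $[X]=[X']+[X\setminus X']$ for $X'$ closed in $X$. Every additive invariant of varieties factors through it. Writing $\LL=[\A^1]$, motivic integrals take their values in the localization $\cM_k=K_0(\Var_k)[\LL^{-1}]$ or in its dimensional completion $\widehat{\cM}_k$. The Grothendieck ring of stacks $K_0(\Stck_k)$ sits between these two rings.

The structure of these rings is only partly understood; see \cite{NS,CNS} for surveys. Bittner \cite{Bi} gave a presentation of $K_0(\Var_k)$ by blow-up relations, and Larsen and Lunts \cite{LL} identified its quotient by $\LL$ with the free abelian group on stable birational classes. Poonen \cite{Po} proved that it is not a domain. Further zero divisors were found by Koll\'ar \cite{Ko}, by Ekedahl \cite{Ek} in the completion, and by Borisov \cite{Bo}, who showed that $\LL$ itself is one.
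\vspace{10pt}

Two basic questions have, to our knowledge, remained open: is the additive group of $K_0(\Var_k)$ torsion-free, and is the ring $K_0(\Var_k)$ reduced?

There is no lack of invariants with torsion values. For instance, abelian varieties with an action of a ring of integers give rise to ideal classes, and this is the source of the zero divisors in \cite{Po,Ek}. The difficulty is to find the relations. The finiteness of the class group yields isomorphisms $A^h\simeq A'^{\,h}$, hence the multiplicative relation $[A]^h=[A']^h$, but it does not yield an additive one.
\vspace{10pt}

In this paper we answer both questions in the negative. Our main result is the following.

\begin{thmx}\label{thm:torsion}
Let $k$ be a field of characteristic zero, and let $R$ be one of the rings
$$K_0(\Var_k),\qquad \cM_k,\qquad K_0(\Stck_k),\qquad \widehat{\cM}_k.$$
Then every finite abelian group is isomorphic to a subgroup of the additive group of $R$.
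\end{thmx}

If $e\in R$ has additive order $N^2$, then $Ne$ has order $N$ and $(Ne)^2=(N^2e)e=0$. We therefore obtain:

\begin{corx}\label{cor:nilpotent}
For every $N\geqslant 2$, the ring $R$ contains an element of additive order $N$ whose square is zero. In particular, $R$ is not reduced.
\end{corx}

The relations we need come from a statement about the equivariant Grothendieck ring $K_0^G(\Var_k)$ of a finite group $G$ (see Definition \ref{defn:equivariant}). Recall that a finite group is \emph{hypoelementary} if, for some prime $p$, it has a normal $p$-subgroup with cyclic quotient.

\begin{thmx}\label{thm:induction}
Let $G$ be a finite group and let $y\in K_0^G(\Var_k)$. Assume that $y$ restricts to zero on every hypoelementary subgroup of $G$. Then $P(\LL)\,y=0$ for some non-zero polynomial $P\in\Z[t]$.
\end{thmx}

The proof is toric. If $G$ is not hypoelementary, a theorem of Conlon \cite{Co} leads to a $G$-lattice with two permutation bases, having different numbers of fixed elements. The associated torus is then the open stratum of two affine spaces with linear $G$-actions, and comparing the two stratifications gives the polynomial $P$.

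Now write $P=cP_0$, with $c\in\Z$ and $P_0$ primitive. The class $P_0(\LL)y$ is killed by $c$. On the other hand, the invariants we use take values in polynomials with coefficients in a class group, and multiplication by a primitive polynomial is injective there. It is thus enough to find a class $y$ that vanishes on hypoelementary subgroups and still carries an ideal class of large order. We build it from an ideal which becomes principal in a cyclotomic field.

Over $\Q$ there is also an example involving only points and affine spaces. Let $\alpha$ be a root of $t^3-12t-14$. We show in Proposition \ref{prop:example} that the product of
$$\big([\Spec\Q(\alpha)]-1\big)\big([\Spec\Q(\sqrt[5]{2})]-1\big)\big([\Spec\Q(\sqrt5)]-2\big)$$
with a suitable polynomial in $\LL$ is a non-zero torsion element of $K_0(\Var_\Q)$.
\vspace{10pt}

The paper is organized as follows. Section \ref{sec:prelim} fixes the notation, states the results we quote, and sets up the invariants with values in class groups. Theorem \ref{thm:induction} is proved in Section \ref{sec:toric}. In Section \ref{sec:torsion} we construct the torsion classes, prove Theorem \ref{thm:torsion}, and relate the construction to earlier ones.

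\section{Preliminaries}\label{sec:prelim}
Throughout, $k$ is a field of characteristic zero. A variety is a reduced separated $k$-scheme of finite type, not necessarily connected. A polynomial in $\Z[t]$ is \emph{primitive} if its coefficients have greatest common divisor $1$.

\subsection{Grothendieck rings}\label{subsec:rings}
Let $F^r\cM_k$ be the subgroup of $\cM_k$ generated by the classes $[X]\LL^{-j}$ with $\dim X-j\leqslant -r$, and set $\widehat{\cM}_k=\varprojlim_r\cM_k/F^r\cM_k$. The Grothendieck ring $K_0(\Stck_k)$ of stacks with affine stabilizers is the localization of $\cM_k$ at the elements $\LL^i-1$ for $i\geqslant1$, by \cite{Ek}. These elements are invertible in $\widehat{\cM}_k$, so there are ring homomorphisms
\begin{equation}\label{equ:chain}
K_0(\Var_k)\longrightarrow\cM_k\longrightarrow K_0(\Stck_k)\longrightarrow\widehat{\cM}_k.
\end{equation}

\begin{theo}[{\cite[Theorem 3.1 and Remark 3.2]{Bi}}]\label{thm:bittner}
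The group $K_0(\Var_k)$ is presented by the isomorphism classes of smooth projective varieties, with the relations $[\varnothing]=0$ and
$$[\Bl_CX]-[D]=[X]-[C],$$
where $C\subset X$ is a smooth closed subvariety and $D$ is the exceptional divisor.
\end{theo}

\subsection{Equivariant Grothendieck rings}
Let $G$ be a finite group. By a $G$-variety we mean a quasi-projective variety with an action of $G$. A finite $G$-set is viewed as a $G$-variety of dimension zero.

\begin{defn}\label{defn:equivariant}
The group $K_0^G(\Var_k)$ is generated by the isomorphism classes of $G$-varieties, with the relations:
\begin{itemize}
\itemsep0pt
\item[-] $[X]=[X']+[X\setminus X']$ for each closed $G$-stable subvariety $X'\subset X$;
\item[-] $[V]=[X\times\A^r]$ for each $G$-equivariant vector bundle $V\to X$ of rank $r$, where $G$ acts trivially on $\A^r$.
\end{itemize}
The product of $G$-varieties makes it a $\Z[\LL]$-algebra.
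\end{defn}

For a subgroup $H\subset G$, restriction $\Res^G_H$ is a homomorphism of $\Z[\LL]$-algebras, and induction $\Ind_H^G[X]=[G\times^HX]$ is $\Z[\LL]$-linear. The isomorphism $X'\times(G\times^HX)\simeq G\times^H(X'\times X)$, for a $G$-variety $X'$, gives the projection formula
\begin{equation}\label{equ:projection}
y\cdot\Ind_H^G(w)=\Ind_H^G\big(\Res_H^G(y)\cdot w\big).
\end{equation}

Let $Y$ be a $G$-variety on which $G$ acts freely. An equivariant vector bundle on $X\times Y$ descends to a vector bundle on $(X\times Y)/G$, which is Zariski locally trivial. Hence we get a $\Z[\LL]$-linear map
\begin{equation}\label{equ:borel}
\beta_Y:K_0^G(\Var_k)\longrightarrow K_0(\Var_k),\qquad [X]\longmapsto[(X\times Y)/G].
\end{equation}
It sends $[G/H]\cdot[X]$ to $[(X\times Y)/H]$.

\subsection{Permutation lattices}
For a finite $G$-set $U$ we write $\Z[U]$ for its permutation lattice. We use two classical results, both of which can be found in \cite[\S\S80--81]{CR}.

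\begin{theo}[Burnside]\label{thm:burnside}
The functions $H\mapsto|U^H|$, for $U$ a finite $G$-set, span over $\Q$ the space of conjugation-invariant functions on the set of subgroups of $G$.
\end{theo}

\begin{theo}[Conlon {\cite{Co}}, see also {\cite{Sc}}]\label{thm:conlon}
Let $U,U'$ be finite $G$-sets and let $p$ be a prime. Assume that $|U^H|=|U'^H|$ for every subgroup $H\subset G$ having a normal $p$-subgroup with cyclic quotient. Then $\Z_p[U]\simeq\Z_p[U']$ as $\Z_p[G]$-modules.
\end{theo}

\subsection{Steinitz classes}
Let $\cO$ be the ring of integers of a number field. We write its class group $\Cl(\cO)$ additively. An \emph{$\cO$-lattice} is a finitely generated torsion-free $\cO$-module. Its \emph{Steinitz class} $\St\in\Cl(\cO)$ is the class of its top exterior power. This class is additive in direct sums, and it vanishes exactly on free modules.

\begin{lem}\label{lem:measure}
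Assume given, for each smooth projective $k$-variety $X$ and each $i\in\Z$, an isomorphism class of $\cO$-lattices $\Phi^i(X)$, depending only on the isomorphism class of $X$, such that:
\begin{itemize}
\itemsep0pt
\item[-] $\Phi^i$ sends disjoint unions to direct sums, and $\Phi^i(X)=0$ unless $-1\leqslant i\leqslant\dim X$;
\item[-] $\Phi^i(\PP(V))\simeq\bigoplus_{j=0}^{c-1}\Phi^{i-j}(X)$ for each vector bundle $V$ of rank $c$ on $X$;
\item[-] $\Phi^i(\Bl_CX)\simeq\Phi^i(X)\oplus\bigoplus_{j=1}^{c-1}\Phi^{i-j}(C)$ for each smooth closed $C\subset X$ of pure codimension $c\geqslant1$.
\end{itemize}
Then $[X]\mapsto\sum_i\St(\Phi^i(X))\,t^i$ defines an additive map
$$\theta:\cM_k\longrightarrow\Cl(\cO)[t,t^{-1}].$$
It satisfies $\theta(\LL\xi)=t\,\theta(\xi)$, and it sends $F^r\cM_k$ to elements of degree at most $-r$.
\end{lem}

\begin{proof}
The relations of Theorem \ref{thm:bittner} hold by assumption, so $\theta$ is well defined on $K_0(\Var_k)$. Applying the second condition to $X\times\PP^1$ gives $\theta(\LL\xi)=t\,\theta(\xi)$, so $\theta$ extends to $\cM_k$. By resolution of singularities, the class of a variety of dimension $d$ is a combination of classes of smooth projective varieties of dimension at most $d$. This gives the last claim.
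\end{proof}

\begin{ex}\label{ex:hodge}
Let $k=\C$, and let $W$ be a torsion-free integral Hodge structure of weight $2$ on which $\cO$ acts. Set
$$\Phi^i(X)=\Hom_{\HS}\big(W(-i),\,H^{2+2i}(X,\Z)/\mathrm{torsion}\big),$$
with $\cO$ acting through $W$. The projective bundle and blow-up formulas hold for integral Hodge structures \cite[\S7.3.3]{Vo}, so Lemma \ref{lem:measure} applies. We denote the resulting map by $\theta_W$.
\end{ex}

\begin{ex}\label{ex:galois}
Let $k=\Q$, and let $M$ be an $\cO$-lattice with an $\cO$-linear action of a finite quotient of $\Gamma=\Gal(\overline\Q/\Q)$. Let $N^i$ denote the group of cycles of codimension $i$ modulo numerical equivalence, which is finitely generated and free. Set
$$\Phi^i(X)=\Hom_\Gamma\big(N^i(X_{\overline\Q}),M\big).$$
The two formulas hold for integral Chow motives over $\Q$ by \cite{Ma}, hence for the $\Gamma$-modules $N^i$. We denote the resulting map by $\theta_M$.
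\end{ex}

\begin{lem}\label{lem:primitive}
Multiplication by a primitive polynomial is injective on $\Cl(\cO)[t,t^{-1}]$. In particular, it preserves the additive order of every element.
\end{lem}

\begin{proof}
The finite group $\Cl(\cO)$ has a filtration with quotients of the form $\F_p$. A primitive polynomial is non-zero in each of the domains $\F_p[t,t^{-1}]$.
\end{proof}

\subsection{Hodge structures of CM type}
Our integral Hodge structures are torsion-free and polarizable. Such a structure is of \emph{CM type} if its Hodge group (or special Mumford--Tate group) is commutative. This holds for the cohomology of an abelian variety with complex multiplication, and is preserved by direct sums and substructures.

\begin{lem}\label{lem:hodge}
Let $V,V'$ be integral Hodge structures of CM type. Let $E,E'$ be complex elliptic curves without complex multiplication, and set $\Lambda=H^1(E,\Z)$, $\Lambda'=H^1(E',\Z)$. Then:
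\begin{enumerate}
\itemsep0pt
\item $\Hom_{\HS}(V\otimes\Lambda,V')=0$;
\item $\Hom_{\HS}(V\otimes\Lambda,V'\otimes\Lambda')=0$ if $E$ and $E'$ are not isogenous;
\item the map $f\mapsto f\otimes\mathrm{id}$ identifies $\Hom_{\HS}(V,V')$ with $\Hom_{\HS}(V\otimes\Lambda,V'\otimes\Lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D$ be the derived group of the Hodge group of $V\oplus V'\oplus\Lambda\oplus\Lambda'$. It acts trivially on $V_\Q$ and $V'_\Q$. The Hodge group of $\Lambda\oplus\Lambda'$ is a connected reductive subgroup of $\SL_2\times\SL_2$ which surjects onto both factors. It thus has finite centre and is semisimple, so $D$ surjects onto it. It follows that
$$(\Lambda_\Q^\vee)^D=0,\qquad \Hom(\Lambda_\Q,\Lambda'_\Q)^D=\Hom_{\HS}(\Lambda,\Lambda')_\Q,\qquad\End(\Lambda_\Q)^D=\Q\cdot\mathrm{id}.$$
Morphisms of Hodge structures are $D$-invariant, which proves the first two claims. In the third case every morphism has the form $f\otimes\mathrm{id}$ with $f\in\Hom(V_\Q,V'_\Q)$. This map is integral and respects the Hodge decompositions if and only if $f$ does.
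\end{proof}

\section{Relations from toric strata}\label{sec:toric}
This section is devoted to the following statement from the introduction.

\begin{thmC}
Let $G$ be a finite group and let $y\in K_0^G(\Var_k)$. Assume that $\Res^G_H(y)=0$ for every hypoelementary subgroup $H\subset G$. Then $P(\LL)\,y=0$ for some non-zero polynomial $P\in\Z[t]$.
\end{thmC}

\subsection{Notation and strategy}
For a finite $G$-set $Z$, let $\A^Z$ be the affine space with coordinates indexed by $Z$, and let $\T_Z\subset\A^Z$ be its open torus. The character lattice of $\T_Z$ is $\Z[Z]$, so the $G$-variety $\T_Z$ depends only on this $G$-lattice. We set
$$\Pi_Z(t)=\prod_{o\in Z/G}\big(t^{|o|}-1\big),$$
the product being over the orbits. This polynomial is monic of degree $|Z|$, and its coefficient of $t^{|Z|-1}$ is $-|Z^G|$.

Let $\cI\subset K_0^G(\Var_k)$ be the sum of the images of $\Ind_H^G$ over all proper subgroups $H$. It is an ideal by \eqref{equ:projection}. The proof has three steps.
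\begin{itemize}
\itemsep0pt
\item (Section \ref{subsec:strata}) The toric stratification of $\A^Z$ gives $[\T_Z]\equiv\Pi_Z(\LL)$ modulo $\cI$.
\item (Section \ref{subsec:tori}) If $G$ is not hypoelementary, there are $G$-sets $Z_+,Z_-$ with $\T_{Z_+}\simeq\T_{Z_-}$ and $\Pi_{Z_+}\neq\Pi_{Z_-}$.
\item (Section \ref{subsec:polynomial}) The ideal $\cI$ then contains the value at $\LL$ of a non-zero polynomial, and we conclude by induction on $|G|$.
\end{itemize}

\subsection{The class of a permutation torus}\label{subsec:strata}
The following is a coarse form of the computation of the class of a quasi-split torus by R\"okaeus \cite{Ro}.

\begin{lem}\label{lem:strata}
For every finite $G$-set $Z$, we have $[\T_Z]\equiv\Pi_Z(\LL)$ modulo $\cI$.
\end{lem}

\begin{proof}
The toric strata of $\A^Z$ are the tori $\T_S$, for $S\subset Z$, and $G$ permutes them. If $S$ has stabilizer $H\neq G$, the union of the translates of $\T_S$ has class $\Ind_H^G[\T_S]\in\cI$. Since $G$ acts linearly on $\A^Z$, we obtain
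$$\LL^{|Z|}=[\A^Z]\equiv\sum_{S}[\T_S]\pmod{\cI},$$
where $S$ runs over the $G$-stable subsets of $Z$. These subsets are the unions of orbits, so we also have
$$t^{|Z|}=\prod_{o\in Z/G}\big((t^{|o|}-1)+1\big)=\sum_S\Pi_S(t).$$
The lemma follows by induction on $|Z|$.
\end{proof}

\subsection{Construction of the tori}\label{subsec:tori}

\begin{lem}\label{lem:two bases}
If $G$ is not hypoelementary, there exist finite $G$-sets $Z_+$ and $Z_-$ such that $\Z[Z_+]\simeq\Z[Z_-]$ as $G$-lattices and $|Z_+^G|\neq|Z_-^G|$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:burnside}, there are finite $G$-sets $U,U'$ with $|U^H|=|U'^H|$ for all $H\neq G$, and with $|U^G|\neq|U'^G|$. Set $L=\Z[U]$ and $L'=\Z[U']$. As $G$ is not hypoelementary, Theorem \ref{thm:conlon} gives $L\otimes\Z_p\simeq L'\otimes\Z_p$ for every prime $p$.

We have $\Hom_G(L,L')\otimes\Z_p=\Hom_G(L\otimes\Z_p,L'\otimes\Z_p)$. By the Chinese remainder theorem, given finitely many primes, there is thus an equivariant map $L\to L'$ which is invertible modulo each of them. We may therefore choose equivariant maps $f,g:L\to L'$ whose determinants $d,e$ are non-zero and coprime. The maps $f'=df^{-1}$ and $g'=eg^{-1}$ are integral and equivariant. Pick integers $u,v$ with $ud+ve=1$, and consider
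$$\begin{pmatrix}f\otimes1&-v(1\otimes g')\\ 1\otimes g&u(f'\otimes1)\end{pmatrix}:\ (L\otimes L)\oplus(L'\otimes L')\longrightarrow(L'\otimes L)\oplus(L\otimes L').$$
Multiplying out shows that this is an isomorphism, with inverse
$$\begin{pmatrix}u(f'\otimes1)&v(1\otimes g')\\ -1\otimes g&f\otimes1\end{pmatrix}.$$
Hence the $G$-sets
$$Z_+=(U\times U)\sqcup(U'\times U'),\qquad Z_-=(U'\times U)\sqcup(U\times U')$$
have isomorphic permutation lattices. Finally, $|Z_+^G|-|Z_-^G|=(|U^G|-|U'^G|)^2\neq0$.
\end{proof}

\subsection{Construction of the polynomial}\label{subsec:polynomial}

\begin{proof}[Proof of Theorem \ref{thm:induction}]
We argue by induction on $|G|$. If $G$ is hypoelementary, then $y=0$. Otherwise, for each proper subgroup $H$ there is a non-zero $P_H\in\Z[t]$ with $P_H(\LL)\Res^G_H(y)=0$. Let $Q$ be the product of the $P_H$. The class $Q(\LL)y$ restricts to zero on every proper subgroup, so it annihilates $\cI$ by \eqref{equ:projection}.

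Take $Z_+$ and $Z_-$ as in Lemma \ref{lem:two bases}. The $G$-varieties $\T_{Z_+}$ and $\T_{Z_-}$ are isomorphic, so Lemma \ref{lem:strata} gives $\Pi_{Z_+}(\LL)-\Pi_{Z_-}(\LL)\in\cI$. The two polynomials have the same degree and different subleading coefficients. Thus $P=(\Pi_{Z_+}-\Pi_{Z_-})\,Q$ is non-zero, and $P(\LL)y=0$.
\end{proof}

\section{Torsion classes}\label{sec:torsion}
We will deduce Theorem \ref{thm:torsion} from the following statement.

\begin{prop}\label{prop:main}
Let $N\geqslant2$. There exist a torsion element $\eps\in K_0(\Var_\Q)$, a ring of integers $\cO$ and a Hodge structure $W$ as in Example \ref{ex:hodge}, such that the order of $\theta_W(\eps_\C)$ is a multiple of $N$.
\end{prop}

\subsection{Setting and plan of the proof}
Set $m=2N$. Choose two distinct primes $q_1,q_2>18$ congruent to $1$ modulo $m$, and put $n=q_1q_2$. Let $K=\Q(\zeta_{nm})$, so that
$$\Gal(K/\Q)=(\Z/q_1)^\times\times(\Z/q_2)^\times\times(\Z/m)^\times.$$
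Let $\sigma=(s_1,s_2,1)$, where $s_1$ and $s_2$ both have order $m$. We write $F$ for the fixed field of $\sigma$ and $\cO$ for its ring of integers. The field $F$ is abelian over $\Q$ and contains $\zeta_m$, so it is a CM field.

Our group is
$$G=\mu_n\rtimes\langle\sigma\rangle,$$
where $\mu_n\subset K^\times$ is the group of $n$-th roots of unity. It acts $\cO$-linearly on $M=\Z[\zeta_{nm}]$, with $\mu_n$ acting by multiplication. Let $M'$ be the same $\cO$-lattice with the same action of $\mu_n$, but with $\sigma$ acting by $u\mapsto\zeta_m^{-1}\sigma(u)$.

We also set $G_1=\mu_{q_2}\rtimes\langle\sigma\rangle$ and $G_2=\mu_{q_1}\rtimes\langle\sigma\rangle$, and $Z_i=G/G_i$. The set $Z_i$ is an affine line over $\F_{q_i}$, on which $G$ acts by affine maps. The kernel of this action is contained in $\mu_n$, because $s_i$ has order $m$. Moreover $Z_1\times Z_2\simeq G/\langle\sigma\rangle$.

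The proof goes as follows.
\begin{itemize}
\itemsep0pt
\item[-] (Section \ref{subsec:ideal}) The $\sigma$-invariants of $M'$ define an ideal class of order divisible by $N$.
\item[-] (Section \ref{subsec:class}) We realize $M$ and $M'$ by abelian varieties with $G$-action, and build from them a class $y$ to which Theorem \ref{thm:induction} applies.
\item[-] (Section \ref{subsec:descent}) We turn $y$ into a class in $K_0(\Var_\Q)$, and recover the ideal class from its cohomology.
\end{itemize}

\subsection{The ideal class}\label{subsec:ideal}
The $\sigma$-invariants of $M$ and of $M'$ are respectively $\cO$ and
$$\fa=\{u\in M\mid\sigma(u)=\zeta_mu\}.$$
The argument below is the one used by Brinkhuis \cite{Br} to obstruct normal integral bases in unramified extensions of CM fields.

\begin{lem}\label{lem:ideal}
The $\cO$-lattice $\fa$ has rank one, and the order of $\St(\fa)$ is a multiple of $N$.
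\end{lem}

\begin{proof}
The inertia group in $\Gal(K/\Q)$ of any finite prime lies in one of the three factors. A non-trivial power of $\sigma$ has non-trivial components in the first two. Hence $K/F$ is unramified at all finite primes, that is, $M$ is a Galois \'etale $\cO$-algebra with group $\langle\sigma\rangle$. The action of $\sigma$ on $M'$ is $M$-semilinear, so Galois descent gives $\fa\otimes_\cO M\simeq M'$. Thus $\fa$ has rank one and $\fa M=M$.

Assume that $j\St(\fa)=0$ for some $j\geqslant1$. The product $\fa^j\subset M$ is isomorphic to $\fa^{\otimes j}$, so it is generated over $\cO$ by a single element $u$. This element is a unit of $M$, because $\fa^jM=M$, and it satisfies $\sigma(u)=\zeta_m^ju$.

The algebraic integer $w=u/\overline u$ has all its conjugates of absolute value $1$, so it is a root of unity. As $\sigma$ commutes with complex conjugation, we have $\sigma(w)/w=\zeta_m^{2j}$. The roots of unity in $K$ form the group $\mu_n\times\mu_m$, and $\sigma$ fixes $\mu_m$, so $\sigma(w)/w\in\mu_n$. Since $n$ and $m$ are coprime, $\zeta_m^{2j}=1$. Hence $N$ divides $j$.
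\end{proof}

\subsection{The equivariant class}\label{subsec:class}

\begin{lem}
There is a complex abelian variety $A$ with complex multiplication such that $\End(A)=\cO$.
\end{lem}

\begin{proof}
Write $[F:\Q]=2g$. We have $2g\geqslant q_2-1$, so $g\geqslant9$. By \cite[\S8]{Sh}, it is enough to find a CM type $\Psi$ of $F$ with trivial stabilizer in $\Gal(F/\Q)$: the abelian variety $\C^g/\Psi(\cO)$ is then simple, with endomorphism ring $\cO$.

There are $2^g$ CM types. If $\tau\neq1$ fixes one of them, then no power of $\tau$ is complex conjugation. So $\langle\tau\rangle$ acts freely on the $g$ pairs of conjugate embeddings, and it fixes at most $2^{g/2}$ types. We conclude since $2g\cdot2^{g/2}<2^g$ for $g\geqslant9$.
\end{proof}

Set $W_0=H^1(A,\Z)$. This is a projective $\cO$-module with $\End_{\HS}(W_0)=\cO$. Every $\cO$-lattice $L$ is a direct summand of a free one, so we have
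\begin{equation}\label{equ:hom}
\Hom_{\HS}(W_0,W_0\otimes_\cO L)\simeq L.
\end{equation}
The polarizable Hodge structures $W_0\otimes_\cO M$ and $W_0\otimes_\cO M'$ define abelian varieties $B$ and $B'$, isogenous to $A^m$, on which $G$ acts by group automorphisms:
$$H^1(B,\Z)=W_0\otimes_\cO M,\qquad H^1(B',\Z)=W_0\otimes_\cO M'.$$
By construction, $B$ and $B'$ are the same abelian variety with the same action of $\mu_n$.

By \cite[Proposition 15]{Se}, there is a smooth three-dimensional complete intersection $Y$ in a projective space over $\overline\Q$ on which $G$ acts freely. Abelian varieties with complex multiplication, and their endomorphisms, are defined over $\overline\Q$. We fix a number field $k_0\subset\C$, Galois over $\Q$, over which $B$, its two actions of $G$, and the $G$-variety $Y$ are all defined. From now on we view these objects over $k_0$, and we set
$$y=\big([Z_1]-1\big)\big([Z_2]-1\big)\big([B']-[B]\big)\in K_0^G(\Var_{k_0}).$$

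\begin{lem}\label{lem:vanishing}
The class $y$ restricts to zero on every hypoelementary subgroup $H\subset G$.
\end{lem}

\begin{proof}
Write $z=[B']-[B]$. It restricts to zero on $\mu_n$, which settles the case $H\subset\mu_n$.

Assume that $H$ does not contain $\mu_{q_i}$, for some $i$. As $\mu_{q_i}$ is the only Sylow $q_i$-subgroup of $G$, the order of $H$ is prime to $q_i$. So $H$ fixes a point of the affine line $Z_i$, namely the barycenter of any orbit. An affine map fixing two points is the identity, so the stabilizer in $H$ of any other point is contained in $\mu_n$. Therefore $\Res^G_H([Z_i]-1)$ is a sum of classes $\Ind_{H'}^H(1)$ with $H'\subset\mu_n$. Each of them annihilates $\Res^G_H(z)$ by \eqref{equ:projection}.

In the remaining case $H$ strictly contains $\mu_n$, and so contains a power $\sigma^j\neq1$. This element acts non-trivially on both $\mu_{q_1}$ and $\mu_{q_2}$, so the commutator subgroup of $H$ is $\mu_n$. The commutator subgroup of a hypoelementary group has prime power order, so this case does not occur.
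\end{proof}

\subsection{Descent to the rational numbers}\label{subsec:descent}
For a subgroup $H\subset G$, consider the smooth projective $k_0$-varieties
$$X_H=(B\times Y)/H,\qquad X'_H=(B'\times Y)/H,$$
and write $\delta_H=[X'_H]-[X_H]$. Expanding $y$ and applying \eqref{equ:borel} gives
\begin{equation}\label{equ:expansion}
\beta_Y(y)=\delta_{\langle\sigma\rangle}-\delta_{G_1}-\delta_{G_2}+\delta_G.
\end{equation}
For $\tau\in\Gal(k_0/\Q)$ we denote by $X^\tau$ the conjugate of a $k_0$-variety $X$. Cohomology is taken with respect to the inclusion $k_0\subset\C$.

\begin{lem}\label{lem:cohomology}
We have
$$H^1(X_{\langle\sigma\rangle},\Z)\simeq W_0,\qquad H^1(X'_{\langle\sigma\rangle},\Z)\simeq W_0\otimes_\cO\fa,$$
and $H^1(X_H,\Z)=H^1(X'_H,\Z)=0$ for $H\in\{G_1,G_2,G\}$. Moreover, for all $H$ and $\tau$, the cohomology of $X_H^\tau$ and of $X_H'^{\,\tau}$ in degrees at most $2$, taken modulo torsion, is of CM type.
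\end{lem}

\begin{proof}
By the Lefschetz hyperplane theorem, each $Y^\tau$ is simply connected and satisfies $H^2(Y^\tau,\Q)=\Q(-1)$. As $H$ fixes the origin of $B$, we get $\pi_1(X_H)=\pi_1(B)\rtimes H$. Since $W_0$ is flat over $\cO$, it follows that
$$H^1(X_H,\Z)=H^1(B,\Z)^H=W_0\otimes_\cO M^H.$$
The same holds for $X'_H$ and $M'$. If $H$ contains a non-trivial element of $\mu_n$, then $M^H=M'^H=0$. This proves the first claims.

The rational cohomology of $X_H^\tau$ and of $X_H'^{\,\tau}$ embeds in that of $B^\tau\times Y^\tau$, and $B^\tau$ has complex multiplication. The last claim now follows from the K\"unneth formula.
\end{proof}

If we view a $k_0$-variety as a $\Q$-variety, its base change to $\C$ is the disjoint union of all its conjugates. Their contributions to the ideal class could cancel, so we separate them with an elliptic curve.

Let $p$ be a prime that splits completely in $k_0$, and let $\mathfrak p$ be a prime above it. Choose an elliptic curve $E$ over $k_0$ whose $j$-invariant has negative valuation at $\mathfrak p$ and is integral at the other primes above $p$. No conjugate of $E$ has complex multiplication, since $j(E)$ is not an algebraic integer. For $\tau\neq1$, the curve $E^\tau$ has potentially good reduction at $\mathfrak p$ while $E$ does not. So $E$ and $E^\tau$ are not isogenous over $\overline\Q$, nor over $\C$.

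Let $\eta\in K_0(\Var_\Q)$ be the image of $\beta_Y(y)\cdot[E]$ under the map $K_0(\Var_{k_0})\to K_0(\Var_\Q)$ which views a $k_0$-variety as a $\Q$-variety. We set
$$W=W_0\otimes_\Z H^1(E,\Z),$$
with $\cO$ acting on the first factor.

\begin{lem}\label{lem:constant term}
The coefficient of $t^0$ in $\theta_W(\eta_\C)$ is $\St(\fa)$.
\end{lem}

\begin{proof}
Let $X$ be one of the eight varieties in \eqref{equ:expansion}. It contributes to $\eta_\C$, with its sign, the disjoint union of the complex varieties $X^\tau\times E^\tau$. By the K\"unneth formula,
$$H^2(X^\tau\times E^\tau,\Z)=H^2(X^\tau,\Z)\oplus\big(H^1(X^\tau,\Z)\otimes H^1(E^\tau,\Z)\big)\oplus\Z(-1).$$
By Lemmas \ref{lem:cohomology} and \ref{lem:hodge}, $W$ has no non-zero morphism to the first summand modulo torsion, nor to the third. If $\tau\neq1$, it has none to the second either. For $\tau=1$, the morphisms to the second summand form the $\cO$-lattice $\Hom_{\HS}(W_0,H^1(X,\Z))$.

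By Lemma \ref{lem:cohomology} and \eqref{equ:hom}, this lattice is $\fa$ for $X=X'_{\langle\sigma\rangle}$, it is $\cO$ for $X=X_{\langle\sigma\rangle}$, and it is zero in the six other cases.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
By Lemma \ref{lem:vanishing} and Theorem \ref{thm:induction}, there is a non-zero $P\in\Z[t]$ with $P(\LL)y=0$. The class $\eta$ is the image of $y$ under a $\Z[\LL]$-linear map, so $P(\LL)\eta=0$. Write $P=cP_0$, with $c\geqslant1$ and $P_0$ primitive, and set
$$\eps=P_0(\LL)\,\eta.$$
Then $c\,\eps=0$. By Lemma \ref{lem:primitive}, the element $\theta_W(\eps_\C)=P_0(t)\,\theta_W(\eta_\C)$ has the same order as $\theta_W(\eta_\C)$. This order is a multiple of $N$ by Lemmas \ref{lem:constant term} and \ref{lem:ideal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
It is enough to embed $(\Z/N)^s$ in $R$, for all $N\geqslant2$ and $s\geqslant1$. Take $\eps$ and $W$ as in Proposition \ref{prop:main}, and let $\eps_R$ be the image of $\eps$ in $R$.

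Let $Q\in\Z[t]$ be a non-zero polynomial with $Q(\LL)\eps_R=0$. We claim that $Q\in N\Z[t]$. By \eqref{equ:chain}, the class $Q(\LL)\eps_k$ lies in $F^r\cM_k$ for every $r$. For a given $r$, this involves only finitely many varieties and relations. So it already holds over a finitely generated subfield of $k$, which we may embed in $\C$. As $\eps$ is defined over $\Q$, we obtain $Q(\LL)\eps_\C\in F^r\cM_\C$ for every $r$. Lemma \ref{lem:measure} then gives
$$Q(t)\,\theta_W(\eps_\C)=0.$$
Write $Q=c'Q_0$ with $Q_0$ primitive. By Lemma \ref{lem:primitive} we get $c'\theta_W(\eps_\C)=0$, so $N$ divides $c'$. This proves the claim.

The subgroup of $R$ generated by $\eps_R,\LL\eps_R,\ldots,\LL^{s-1}\eps_R$ is finite, since $\eps$ is torsion. By the claim, it surjects onto $(\Z/N)^s$. Every quotient of a finite abelian group is isomorphic to one of its subgroups, and the theorem follows.
\end{proof}

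\subsection{An example with number fields}
The polynomial $t^3-12t-14$ is irreducible, with discriminant $5\cdot18^2$. Let $\alpha$ be one of its roots, and set
$$\xi=\big([\Spec\Q(\alpha)]-1\big)\big([\Spec\Q(\sqrt[5]{2})]-1\big)\big([\Spec\Q(\sqrt5)]-2\big).$$

\begin{prop}\label{prop:example}
There is a primitive polynomial $P_0$ such that $P_0(\LL)\,\xi$ is a non-zero torsion element of $K_0(\Var_\Q)$.
\end{prop}

\begin{proof}
The Galois closures of $\Q(\alpha)$ and $\Q(\sqrt[5]{2})$ have groups $\F_3\rtimes\F_3^\times$ and $\F_5\rtimes\F_5^\times$, and they intersect in $\Q(\sqrt5)$. Their compositum $\Omega$ thus has Galois group isomorphic to
$$G=\mu_{15}\rtimes\langle\sigma\rangle,\qquad\sigma(\zeta)=\zeta^2,\qquad |G|=60.$$
Let $U_3,U_5,U_2$ be the transitive $G$-sets corresponding to the three fields. Then $\xi=\beta_{\Spec\Omega}(x)$, where $x=([U_3]-1)([U_5]-1)([U_2]-2)$.

Let $H$ be a proper subgroup of $G$. If $H$ acts trivially on $U_2$, then $|U_2^H|=2$. Otherwise $H$ surjects onto $G/\mu_{15}$, so it fails to contain $\mu_q$ for some $q\in\{3,5\}$, and then $|U_q^H|=1$. In both cases the virtual $G$-set $x$ has zero fixed points under $H$. A finite $H$-set is determined by its numbers of fixed points under the subgroups of $H$, so $x$ restricts to zero on every proper subgroup. The group $G$ is not hypoelementary, as its commutator subgroup is $\mu_{15}$. By Theorem \ref{thm:induction}, $P_0(\LL)\xi$ is torsion for some primitive $P_0$.

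The group $G$ acts on $M=\Z[\zeta_{15}]$, linearly over the ring of integers $\cO$ of $F=\Q(\sqrt{-15})$. In the notation of Example \ref{ex:galois}, we have $\theta_M([\Spec\Omega^H])=\St(M^H)$. This vanishes unless $H\cap\mu_{15}$ is trivial. So only the orbits $U_3\times U_5=G/\langle\sigma\rangle$ and $U_3\times U_5\times U_2=G/\langle\sigma^2\rangle$ contribute, and
$$\theta_M(\xi)=\St(\cO')-2\St(\cO)=\St(\cO'),$$
where $\cO'$ is the ring of integers of $F'=\Q(\sqrt{-3},\sqrt5)$.

The quadratic extension $F'/F$ is unramified. If $\cO'$ had an $\cO$-basis, its discriminant would be a unit $d\in\cO^\times=\{\pm1\}$ with $F'=F(\sqrt d)$. This is impossible, since $\sqrt{-1}\notin F'$. Hence $\theta_M(\xi)\neq0$, and $P_0(\LL)\xi\neq0$ by Lemma \ref{lem:primitive}.
\end{proof}

\begin{rem}
The proof shows that every polynomial annihilating $\xi$ has even coefficients, as $\Cl(\cO)$ has order $2$. For the polynomials $\Pi_{Z_+}-\Pi_{Z_-}$ this can be seen directly. The sets $Z_+$ and $Z_-$ have the same permutation character, so they are isomorphic as sets with an action of the cyclic group $\mu_{15}$. A $G$-orbit of size $2^rd$, with $d$ odd, splits into $2^r$ orbits of size $d$ under $\mu_{15}$. Since $t^{2^rd}-1\equiv(t^d-1)^{2^r}$ modulo $2$, we get $\Pi_{Z_+}\equiv\Pi_{Z_-}$ modulo $2$.
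\end{rem}

\subsection{Comparison with other constructions}
\begin{enumerate}
\item The use of ideal classes to distinguish elements of $K_0(\Var_k)$ is due to Poonen \cite{Po}. Invariants built from integral Hodge structures up to direct sum, which survive the inversion of $\LL$, appear in the work of Ekedahl \cite{Ek} and Efimov \cite{Ef}. The map $\theta_W$ is of this kind. What turns these invariants into torsion classes is Theorem \ref{thm:induction}, together with the choice of $y$.

\item Borisov's class \cite{Bo} is killed by a power of $\LL$, and so vanishes in $\cM_k$. Our classes remain non-zero after inverting all primitive polynomials in $\LL$. Like any torsion element, they lie in the ideal generated by $\LL$, because the quotient by this ideal is a free abelian group \cite{LL}. Stable birational geometry therefore does not see them.

\item Non-isomorphic $G$-sets with isomorphic permutation lattices are well known in integral representation theory; Scott \cite{Sc} even found transitive ones. The interplay between permutation lattices and class groups, for metacyclic groups such as the group of order $60$ above, goes back to Endo and Miyata \cite{EM}. Theorem \ref{thm:induction} can be read as an analogue of Conlon's induction theorem for the equivariant Grothendieck ring.

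\item Section \ref{sec:toric} makes no use of the characteristic of $k$. The invariants of Lemma \ref{lem:measure} rest on Bittner's presentation, and Section \ref{sec:torsion} uses Hodge theory. We do not address the analogue of Theorem \ref{thm:torsion} in positive characteristic.
\end{enumerate}

\end{document}
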